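# Formally flat divisors on compact Kähler manifolds are flat: Ueda's problem and degenerate Ricci curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $D$ be an effective divisor on a compact Kähler manifold. We prove that if $\mathcal O(D)$ is unitary flat on every infinitesimal neighbourhood of $D$, then it is unitary flat on an open neighbourhood. No arithmetic condition is imposed, and $D$ may be singular and non-reduced. It follows that no compact complex surface contains a curve of Ueda's class $(\gamma)$. We deduce a formal criterion for Hermitian semipositivity in numerical dimension one, a characterization of Stein complements of smooth curves of square zero, and the absence of Cremer holonomy along compact leaves. We also classify the compact Kähler surfaces that carry a Kähler metric with zero Ricci determinant.

## 1. Introduction

A Kähler metric is *central* if its Ricci endomorphism has constant determinant [M]. Aazami and Maschler [AM] construct noncompact central surfaces with determinant zero. They note that on compact manifolds this case is the hardest to classify; see also [JM].

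On a surface, the condition says that the Ricci form satisfies $\rho\wedge\rho=0$. By Yau's theorem [Y], the problem is to decide when a Chern class contains a $(1,1)$-form of square zero. We solve this for the class of any effective divisor on any compact Kähler manifold. The main step is to settle a convergence problem arising from Ueda's work [U].

Throughout, a *flat bundle* is a line bundle with locally constant transition functions in $U(1)$. Let $D\neq0$ be an effective divisor with compact support $Y$. We regard $kD$ as the complex subspace with ideal $\mathcal O(-kD)$.

**Definition.** The divisor $D$ is *analytically flat* if $\mathcal O(D)$ is isomorphic to a flat bundle on a neighbourhood of $Y$. It is *formally flat* if for every $k\ge1$ there is a flat bundle $N$ near $Y$ with $\mathcal O(D)|_{kD}\cong N|_{kD}$.

For a smooth curve of square zero in a surface, formal flatness is Ueda's condition of *infinite type*. A curve that is formally but not analytically flat is of *class $(\gamma)$*.

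### Previously known results

- Following Arnol'd's work on elliptic curves [A], Ueda [U] proved that a formally flat smooth curve is analytically flat if its normal bundle is torsion or Diophantine. His theorem has been extended to higher dimensions [GS] and to singular curves [K1, S]. Ogawa weakened the Diophantine condition to a Brjuno condition (see [CFSTZ, §1.1]).
- Ueda [U, §5.4] used Cremer germs to construct curves of class $(\gamma)$ in noncompact surfaces. Whether such a curve can lie in a compact surface is a well-known open problem [CLPT, p. 1464], [CFSTZ, §1.3].
- Extending work of Brunella [B], Koike [K3, Theorem 1.1] proved that an effective nef divisor of numerical dimension one on a compact Kähler manifold is Hermitian semipositive if and only if it is analytically flat.
- Chen, Filip, Sun, Tosatti and Zhang [CFSTZ] recently removed the arithmetic condition for smooth anticanonical curves in surfaces, compact or not, and for anticanonical cycles on rational surfaces. They classified the compact Kähler surfaces with $\mathrm{Ric}\ge0$, and excluded class $(\gamma)$ in compact surfaces for curves of genus one. Their method rests on a holomorphic volume form on the complement of the curve.

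### New results

**Theorem A.** *On a compact Kähler manifold, every formally flat effective divisor is analytically flat.*

**Corollary 1.** *No compact complex surface contains a smooth curve of class $(\gamma)$, of any genus.*

Ueda's example shows that compactness is needed. Two natural strengthenings also fail, even on projective surfaces. A formally trivial line bundle near a curve of square zero need not be trivial [K2, Theorem 1.5]. An elliptic curve with non-torsion normal bundle of degree zero need not have a holomorphic tubular neighbourhood [FT].

**Theorem B.** *For an effective divisor $D\ne0$ on a compact Kähler manifold, the following are equivalent.*

1. *$D$ is formally flat.*
2. *$D$ is analytically flat.*
3. *$\mathcal O(D)$ has a smooth metric of semipositive curvature, and $c_1(D)^2=0$ in real cohomology.*
4. *$c_1(D)$ contains a smooth real $(1,1)$-form $\rho$ with $\rho\wedge\rho=0$.*

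The equivalence of (2) and (3) is Koike's theorem. The new implication from (1) shows that, for effective nef divisors of numerical dimension one, semipositivity depends only on the formal neighbourhood.

If $0\ne D\in|mK_X|$ for some integer $m\neq0$, Yau's theorem gives a metric form of the result. The manifold $X$ has a Kähler metric whose Ricci form has rank at most one everywhere if and only if $D$ is formally flat.

The next statement answers, for smooth curves of square zero, the question of which complements are Stein [H, Problem VI.3.4], [CFSTZ, §1.3]. The "if" direction is due to Ueda.

**Corollary 2.** *Let $Y$ be a smooth connected curve with $Y^2=0$ in a compact complex surface $X$. Then $X\setminus Y$ has a plurisubharmonic exhaustion. It is Stein if and only if $Y$ has finite Ueda type and meets every other compact curve.*

**Corollary 3.** *Let $Y$ be a smooth connected hypersurface in a compact Kähler manifold, and suppose it is a leaf of a nonsingular holomorphic foliation defined near $Y$. If its holonomy group is formally linearizable, then it is analytically linearizable.*

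Finally, we answer the question about central metrics.

**Theorem C.** *A compact Kähler surface $X$ admits a Kähler metric with $\det\mathrm{Ric}\equiv0$ if and only if it is one of the following:*

- *(a) a minimal surface of Kodaira dimension $0$ or $1$;*
- *(b) $\mathbb P(\mathcal E)$, with $\mathcal E$ a polystable rank two bundle on an elliptic curve;*
- *(c) a rational surface with $K_X^2=0$ that has a divisor $D\in|-K_X|$ for which $\mathcal O(D)|_D$ is the restriction of a flat bundle.*

*In these cases every Kähler class contains such a metric with $\mathrm{Ric}\geq0$ everywhere or $\mathrm{Ric}\le0$ everywhere.*

Under the extra assumption $\mathrm{Ric}\ge0$, this is contained in [CFSTZ, Theorem 1.3], which also lists the surfaces in (c). Our proof is independent of that result.

### Idea of the proof

We construct a flat equation of $D$ as a power series and prove convergence by majorants, as in [KS, U]. At order $k$ one solves a $\bar\partial$-equation on $D$ with values in $N^{-k}$. Small divisors appear when $N^{-k}$ is close to the trivial bundle.

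There are two new points. First, the recursion can be arranged so that each right-hand side is a $\bar\partial$-closed form with *compact support* in a fixed neighbourhood of $D$ (§5). Second, for such forms, Hodge theory on the ambient manifold gives an estimate with no small divisor (§4). That estimate excludes flat bundles that extend to the whole manifold, which we treat directly in §3.

## 2. Preliminaries

Let $(X,\omega)$ be a connected compact Kähler manifold of dimension $n\ge2$; the case $n=1$ is trivial. Write $D=\sum m_iY_i$, and let $\sigma$ be the canonical section of $\mathcal O(D)$.

By triangulation, $Y$ has arbitrarily small open neighbourhoods $U$ that deformation retract onto it. Flat bundles on $Y$ and on such a $U$ are both classified by the compact Lie group $\mathrm{Hom}(\pi_1(Y),U(1))$ when $Y$ is connected.

**Smooth representatives.** We write $\alpha\equiv\beta \pmod{\sigma^k}$ if $\alpha-\beta$ is $\sigma^k$ times a smooth bundle-valued form.

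Let $f$ be a smooth section of a holomorphic line bundle $L$ near $Y$, with $\bar\partial f\equiv0\pmod{\sigma^k}$. The Dolbeault lemma, applied to $\bar\partial f/\sigma^k$, shows that locally $f$ is congruent to a holomorphic section modulo $\sigma^k$. Thus $f$ defines an element of $H^0(kD,L)$. This element vanishes exactly when $f\equiv0\pmod{\sigma^k}$. By a partition of unity, every element of $H^0(kD,L)$ arises in this way.

**Reductions.** Analytic flatness means that $D$ has local equations whose ratios are locally constant of modulus one. Formal flatness means the same modulo each power of the ideal of $D$. Extracting roots of local equations shows that, for $m\geq 1$, the divisor $mD$ has either property if and only if $D$ does. Both properties can also be checked on each connected component of $Y$.

We may therefore assume in §§2–5 that

> $Y$ is connected, $\gcd(m_i)=1$, and $\mathcal O(D)|_D\cong N|_D$ for a flat bundle $N$ on $U$.

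**The intersection form.** Put $Q(E,E')=\int_Xc_1(E)\,c_1(E')\,\omega^{n-2}$. For a divisor $Z$ defined only near $Y$, we still write $Q(Z,Y_i)=\int_{Y_i}c_1(Z)\,\omega^{n-2}$. If $Z$ is effective and does not contain $Y_i$, this number is nonnegative, and it is zero only if $Z\cap Y_i=\emptyset$.

Since $Q(D,Y_i)=0$ for all $i$, a divisor $E=\sum x_im_iY_i$ satisfies
$$Q(E,E)=-\sum_{i<j}m_im_j\,Q(Y_i,Y_j)\,(x_i-x_j)^2 .$$
This gives Zariski's lemma: for an integral divisor $E$ supported on $Y$,
$$Q(E,E)\ge0\quad\Longrightarrow\quad E\in\mathbb Z D. \tag{1}$$

The next three lemmas are standard in nature. We include proofs because $D$ is arbitrary.

**Lemma 2.1.** *Let $L$ be flat. Let $v$ be a section of $L$ over $Y$ which, in flat frames, is locally the restriction of $g+\bar h$ with $g,h$ holomorphic. Then $v$ is locally constant in flat frames.*

*Proof.* Let $|v|$ attain its maximum $M$ at $p$, and choose a flat unitary frame with $v(p)=M$. Then $\operatorname{Re}v=\operatorname{Re}(g+h)$ has a maximum at $p$. By the maximum principle on analytic sets, $\operatorname{Re}v=M$ near $p$, so $v=M$ near $p$. Hence $\{|v|=M\}$ is open and closed, and $v$ is locally constant on it. ∎

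In particular, the flat bundle in the definition of formal flatness is $N$ for every $k$.

**Lemma 2.2.** *We have $H^0(D,\mathcal O)=\mathbb C$, and $H^0(D,L)=0$ for every nontrivial flat $L$. If $N$ is not torsion, then $H^0(kD,\mathcal O)=\mathbb C$ for all $k\geq1$.*

*Proof.* We follow Ramanujam's connectedness argument. Let $s\in H^0(D,L)$. By Lemma 2.1 we may assume $s|_Y=0$, after subtracting a constant if $L$ is trivial. Put
$$E=\sum\min(m_i,\operatorname{ord}_{Y_i}s)\,Y_i,$$
where orders are computed using local holomorphic lifts. Then $0<E\le D$.

On each component $Y_i$ of $D-E$, the section $s$ induces a nonzero section of $L(-E)$. So $Q(E,Y_i)\le0$ for these components, and $Q(E,E)=-Q(E,D-E)\ge0$. By (1), $E=D$, that is, $s=0$.

The last assertion follows from the exact sequences $0\to N^{-j}|_D\to\mathcal O_{(j+1)D}\to\mathcal O_{jD}\to0$. ∎

**Lemma 2.3.** *Let $e$ be a closed real $1$-form on $U$. If $e^{0,1}\equiv\bar\partial v\pmod\sigma$ near $Y$ for a smooth function $v$, then $e$ is exact.*

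*Proof.* Locally write $e=dp$ with $p$ real. Then $(v-p)|_Y$ is holomorphic. Its imaginary part is the global function $\operatorname{Im}v$, which is constant on $Y$ by Lemma 2.1. So $v-p$ is locally constant on $Y$. Hence $e$ has no periods along loops in $Y$, and $U$ retracts onto $Y$. ∎

## 3. Flat bundles that extend to $X$

This section adapts Hodge-theoretic arguments of Neeman [N]; see also [CLPT].

**Lemma 3.1.** *Suppose $D$ is not analytically flat. Let $F$ be a flat bundle on $X$. Then every smooth $\bar\partial$-closed $F$-valued $(0,1)$-form $\beta$ on $X$ with $\beta\equiv0\pmod\sigma$ is $\bar\partial$-exact.*

*Proof.* By Hodge theory, $\beta=\bar\eta+\bar\partial v$, where $\eta$ is a closed holomorphic $1$-form with values in $F^{-1}$. Suppose $\eta\neq0$.

Locally write $\eta=dh$ with $h$ holomorphic. Then $(\bar h+v)|_Y$ is holomorphic. By Lemma 2.1, $v|_Y$ is locally constant. Thus $h|_Y$ is both holomorphic and antiholomorphic, so it is locally constant. The local primitives of $\eta$ that vanish on $Y$ therefore glue to a nonzero holomorphic section $h$ of $F^{-1}$ near $Y$.

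Write $\operatorname{div}h=E+Z$, where $E>0$ is supported on $Y$ and $Z\ge0$ has no component in $Y$. Since $F$ is flat, $Q(E+Z,Y_i)=0$ for all $i$. Hence $Q(Z,D)=-Q(E,D)=0$, so $Z$ is disjoint from $Y$. Then $Q(E,E)=0$, and (1) gives $E=\ell D$ with $\ell\geq 1$.

So $\ell D$, and therefore $D$, is analytically flat. This contradiction shows that $\eta=0$. ∎

**Proposition 3.2.** *Suppose $D$ is formally flat but not analytically flat. Then:*

- *(i) $H^1(X,\mathcal O(-D))=0$;*
- *(ii) for no $k\ge1$ is $N^{-k}$ the restriction of a flat bundle on $X$. In particular, $N$ is not torsion.*

*Proof.* (i) Let $T$ be a $\bar\partial$-closed $(0,1)$-form with values in $\mathcal O(-D)$. Lemma 3.1 gives $\sigma T=\bar\partial v$. By Lemma 2.2, $v=a+\sigma\psi$ with $a$ constant and $\psi$ smooth. Hence $T=\bar\partial\psi$.

(ii) Suppose $N^{-k}=F|_U$ with $F$ flat on $X$. Formal flatness gives a nowhere zero smooth section $\varepsilon$ of $N(-D)$ near $Y$ with $\bar\partial\varepsilon\equiv0\pmod{\sigma^{k+1}}$. Put $w=\varepsilon\sigma$.

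Using a cutoff, choose a smooth section $g$ of $F$ on $X\setminus Y$ that equals $w^{-k}$ near $Y$. There $\bar\partial g=-kw^{-k}\,\bar\partial\varepsilon/\varepsilon$. So $\bar\partial g$ extends to a smooth closed form on $X$ that is divisible by $\sigma$. Lemma 3.1 gives $\bar\partial g=\bar\partial v$ with $v$ smooth on $X$. Then
$$\frac1{g-v}=\frac{w^k}{1-vw^k}$$
is a holomorphic section of $N^k$ near $Y$ with divisor $kD$. So $D$ is analytically flat, a contradiction. ∎

## 4. An estimate without small divisors

Fix the following data:

- a real cutoff $\chi\in C_c^\infty(U)$ equal to $1$ near $Y$;
- finitely many coordinate balls $B_\alpha\Subset U$ covering $\operatorname{supp}\chi$;
- an open set $V\Subset U$ containing all the $\overline{B_\alpha}$;
- a smooth metric on $\mathcal O(D)$ and an integer $s>n+1$.

For a form with values in $L$ or $L(-D)$, where $L$ is flat on $U$, put
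$$\|a\|_s=C_0\sum_\alpha\|a\|_{H^s(B_\alpha)} .$$
The Sobolev norms are computed in flat unitary frames of $L$ and fixed frames of $\mathcal O(D)$. Flat unitary frames are unique up to constants of modulus one, so the norm is well defined.

We choose $C_0$, independently of the flat bundles involved, so that $\|ab\|_s\le\|a\|_s\|b\|_s$. The norm also controls the $C^1$ norm on each $B_\alpha$.

**Proposition 4.1.** *Assume $H^1(X,\mathcal O(-D))=0$. There is a constant $C$ with the following property.*

*Let $L$ be any flat bundle on $U$ that is not the restriction of a flat bundle on $X$. Let $R$ be a smooth $\bar\partial$-closed $L$-valued $(0,1)$-form supported in $\operatorname{supp}\chi$. Suppose $R\equiv\bar\partial f_0\pmod\sigma$ near $Y$ for some smooth $f_0$.*

*Then there are a smooth section $f$ of $L$ and a smooth $L(-D)$-valued $(0,1)$-form $S$, both supported in $\operatorname{supp}\chi$, such that*
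$$\bar\partial f+\sigma S=R,\qquad \|f\|_s+\|S\|_s\le C\|R\|_s .$$

*Proof.* **Step 1: the minimal solution.** Consider on $V$ the system
$$\bar\partial f+\sigma S=R,\qquad \bar\partial S=0. \tag{2}$$
For smooth pairs, the second equation follows from the first. Cutting off $f_0$ gives a smooth compactly supported solution.

The $L^2(V)$ distributional solutions therefore form a nonempty closed affine subspace. Let $(f,S)$ be its element of least norm. It is orthogonal to $(\sigma\psi,-\bar\partial\psi)$ for every $\psi\in C_c^\infty(V,L(-D))$. Thus
$$\bar\partial^*S=\sigma^*f, \tag{3}$$
where $\sigma^*$ is the pointwise adjoint of multiplication by $\sigma$.

The system (2)–(3) has injective principal symbol, and in flat frames it does not depend on $L$. By interior elliptic regularity, $(f,S)$ is smooth and
$$\|f\|_{s+1}+\|S\|_{s+1}\le C_1\big(\|R\|_s+\|(f,S)\|_{L^2(V)}\big), \tag{4}$$
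with $C_1$ independent of $L$.

The pair
$$\hat f=\chi f,\qquad \hat S=\chi S+\frac{(1-\chi)R-f\,\bar\partial\chi}{\sigma} \tag{5}$$
also solves (2), and it is supported in $\operatorname{supp}\chi$. By (4) and (5), it suffices to prove a uniform bound $\|(f,S)\|_{L^2(V)}\le C_2\|R\|_s$ for the minimal solution.

**Step 2: the limit of a counterexample sequence.** Suppose there is no such bound. Then there are data $L_\nu,R_\nu$ whose minimal solutions satisfy
$$\|(f_\nu,S_\nu)\|_{L^2(V)}=1,\qquad \|R_\nu\|_s\to0 .$$

Choose a space $\mathcal H_X$ of real harmonic $1$-forms on $X$ that maps isomorphically onto the image of $H^1(X,\mathbb R)\to H^1(U,\mathbb R)$. Choose a space $\mathcal H'$ of closed real $1$-forms on $U$ that maps isomorphically onto a complement of this image.

After passing to a subsequence, $L_\nu$ converges to a flat bundle $L$. We may identify $L_\nu$ with the Hermitian bundle $L$ equipped with the connection $\nabla+i\theta_\nu$, where $\theta_\nu\in\mathcal H_X\oplus\mathcal H'$ and $\theta_\nu\to0$. Write
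$$\bar\partial_\theta=\bar\partial+i\theta^{0,1}\wedge{}.$$
Under these identifications, the Sobolev norms for $L_\nu$ and $L$ are uniformly equivalent.

By (4) and Rellich's theorem, a subsequence of $(f_\nu,S_\nu)$ converges in $\|\cdot\|_s$ to a pair $(f,S)$ on $\bigcup B_\alpha$. The limit solves (2)–(3) with $R=0$, so it is smooth. Since $\bar\partial f=-\sigma S$, Lemma 2.2 gives
$$f=a+\sigma\psi,\qquad S=-\bar\partial\psi .$$
Here $\psi$ is smooth, $a$ is constant, and $a=0$ unless $L$ is trivial.

Using (5), define
$$f'_\nu=\hat f_\nu-\sigma\chi\psi,\qquad S'_\nu=\hat S_\nu+\bar\partial_{\theta_\nu}(\chi\psi).$$
These pairs are smooth, are supported in $\operatorname{supp}\chi$, and solve (2) for $(L_\nu,R_\nu)$. Moreover,
$$(f'_\nu,S'_\nu)\longrightarrow\Big(a\chi,\;-a\,\frac{\bar\partial\chi}{\sigma}\Big)\quad\text{in }L^2 . \tag{6}$$
By minimality, $\|(f'_\nu,S'_\nu)\|_{L^2(V)}\ge1$. Hence $a\ne0$, and $L$ is trivial.

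**Step 3: the global contradiction.** Write $\theta_\nu=b_\nu+\tau_\nu e_\nu$, where $b_\nu\in\mathcal H_X$, $e_\nu$ is a unit vector in $\mathcal H'$, and $\tau_\nu>0$. This is possible because $L_\nu$ does not extend to $X$, so $\theta_\nu\notin\mathcal H_X$. We have $b_\nu\to0$, and we may assume $e_\nu\to e\neq0$.

Extend $S'_\nu$ by zero to an $\mathcal O(-D)$-valued form on $X$. The equation $\bar\partial_{\theta_\nu}S'_\nu=0$ becomes
$$\bar\partial_{b_\nu}S'_\nu=-i\tau_\nu\,e_\nu^{0,1}\wedge S'_\nu\qquad\text{on }X .$$
Thus $e_\nu^{0,1}\wedge S'_\nu$ is $\bar\partial_{b_\nu}$-exact on $X$, however small $\tau_\nu$ is. Since $\bar\partial_{b_\nu}^2=0$, Hodge theory gives $\mathcal O(-D)$-valued $(0,1)$-forms $T_\nu$ with
$$\bar\partial_{b_\nu}T_\nu=e_\nu^{0,1}\wedge S'_\nu,\qquad \bar\partial_{b_\nu}^*T_\nu=0 .$$

Because $H^1(X,\mathcal O(-D))=0$, every $\mathcal O(-D)$-valued $(0,1)$-form $T$ satisfies
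$$\|T\|_{H^1(X)}\le C_3\big(\|\bar\partial T\|_{L^2}+\|\bar\partial^*T\|_{L^2}\big).$$
For large $\nu$, the same holds for $\bar\partial_{b_\nu}$ with constant $2C_3$. By (6), the $T_\nu$ are therefore bounded in the Sobolev space $H^1(X)$.

Pass to a weak limit and divide by $-a$. This shows that the smooth form $e^{0,1}\wedge\bar\partial\chi/\sigma$ is $\bar\partial$-exact as a current. It therefore has a smooth primitive $T$:
$$\bar\partial T=e^{0,1}\wedge\frac{\bar\partial\chi}{\sigma}.$$

It follows that $\chi e^{0,1}+\sigma T$ is a $\bar\partial$-closed $(0,1)$-form on $X$. Since $X$ is Kähler, this form equals $b^{0,1}+\bar\partial v$ for a real harmonic $1$-form $b$ and a smooth function $v$. Near $Y$ we obtain
$$(e-b)^{0,1}\equiv\bar\partial v\pmod\sigma .$$
By Lemma 2.3, $[e]=[b|_U]$ in $H^1(U,\mathbb R)$. This contradicts $0\neq e\in\mathcal H'$. ∎

## 5. Proof of Theorem A

Suppose $D$ is formally flat but not analytically flat. By Proposition 3.2, $N$ is not torsion, and Proposition 4.1 applies to all the bundles $N^{-k}$, $k\ge1$, with one constant.

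Before fixing the data of §4, shrink $U$ so that $N(-D)$ has a nowhere zero smooth section $\varepsilon$ on $U$ with $\bar\partial\varepsilon\equiv0\pmod\sigma$. Then $w=\varepsilon\sigma$ is a smooth section of $N$, and
$$\bar\partial w=Aw,\qquad A=wS_0,$$
where $A=\bar\partial\varepsilon/\varepsilon$ and $S_0$ is a smooth $N^{-1}$-valued $(0,1)$-form.

### 5.1. The equation

Let $c$ be the fibre coordinate of $N$ in a flat unitary frame. We look for series
$$W=\sum_{k\ge1}W_kc^k,\qquad S=\sum_{k\ge0}S_kc^k .$$
Here $W_k$ is a smooth section of $N^{-k}$ on $U$, and $S_k$ is a smooth $N^{-k-1}$-valued $(0,1)$-form on $U$. The operator $\bar\partial$ acts on coefficients. Put
$$\Phi=w-ce^W,\qquad \Delta=A-\bar\partial W-\Phi S .$$
Our goal is $\Delta=0$. For any $W$ and $S$, direct differentiation gives
$$\bar\partial\Phi=\Phi\,(A+ce^WS)+ce^W\Delta . \tag{7}$$

Suppose the series are polynomials, or converge in $C^1$ near $Y$ for small $|c|$. At $c=0$ we have $\Phi=w$ and $\partial_c\Phi=-1$. The implicit function theorem gives a unique small solution $c=u(x)$ of $\Phi(x,c)=0$ near $Y$. By uniqueness, $u$ is a section of $N$. It is $C^1$, and smooth in the polynomial case.

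Differentiating $\Phi(x,u(x))=0$ and using (7), we obtain
$$u=w\,e^{-W(x,u)},\qquad \bar\partial u=u\,\frac{\Delta(x,u)}{1+u\,\partial_cW(x,u)} . \tag{8}$$
So a convergent solution of $\Delta=0$ gives a holomorphic section $u$ of $N$ with $u/\sigma$ nowhere zero. This would make $D$ analytically flat, which is the contradiction we seek.

The constant term of $\Delta$ vanishes because $A=wS_0$. For $k\geq1$, the coefficient of $c^k$ vanishes exactly when
$$\bar\partial W_k+wS_k=R_k,\qquad\text{where } R_k:=[c^k]\big(ce^WS\big). \tag{9}$$
The form $R_k$ involves only the $W_j,S_j$ with $j<k$. We solve (9) inductively, subject to
$$W_j=0,\qquad S_j=Aw^{-j-1}\qquad\text{outside }\operatorname{supp}\chi . \tag{10}$$
With $W_0=0$, this holds for $j=0$.

### 5.2. The inductive step is unobstructed

Assume the coefficients with $j<k$ have been constructed. In this subsection, $W$ and $S$ denote the resulting polynomials. Then
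$$\Delta=c^kR_k+O(c^{k+1}). \tag{11}$$

**Claim 1.** $\bar\partial R_k=0$.

On $U\setminus Y$, equations (7) and (11) give the identity of power series
$$\bar\partial\log(\Phi/w)=ce^WS+O(c^{k+1}).$$
So $R_k$ is $\bar\partial$-exact on $U\setminus Y$. By continuity it is $\bar\partial$-closed on $U$.

**Claim 2.** $R_k\equiv\bar\partial f_0\pmod\sigma$ near $Y$, for some smooth section $f_0$ of $N^{-k}$.

Let $u$ be as in (8). Then $\varepsilon_1=u/\sigma$ is a nowhere zero smooth section of $N(-D)$ near $Y$. By (8) and (11),
$$\bar\partial\varepsilon_1/\varepsilon_1\equiv u^kR_k\pmod{\sigma^{k+1}}. \tag{12}$$
Formal flatness gives a nowhere zero smooth section $\varepsilon_2$ of $N(-D)$ near $Y$ with $\bar\partial\varepsilon_2\equiv0\pmod{\sigma^{k+1}}$. The function $g=\varepsilon_1/\varepsilon_2$ satisfies
$$\bar\partial g\equiv g\,u^kR_k\pmod{\sigma^{k+1}} . \tag{13}$$

In particular, $g$ defines an element of $H^0(kD,\mathcal O)$, which equals $\mathbb C$ by Lemma 2.2. After rescaling $\varepsilon_2$, we have $g=1+u^kf_0$ with $f_0$ smooth.

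By (12), $\bar\partial u\equiv0\pmod{\sigma^2}$. So (13) becomes $u^k\bar\partial f_0\equiv u^kR_k\pmod{\sigma^{k+1}}$. Dividing by $u^k$ proves the claim.

### 5.3. Solving with compact support

By (10), outside $\operatorname{supp}\chi$ we have
$$R_k=S_{k-1}=Aw^{-k}=-\tfrac1k\,\bar\partial(w^{-k}).$$
Define the smooth section
$$P_k=\tfrac1k(1-\chi)\,w^{-k}$$
of $N^{-k}$. Then $R_k+\bar\partial P_k$ is $\bar\partial$-closed, is supported in $\operatorname{supp}\chi$, and equals $R_k$ near $Y$.

By Claim 2, Proposition 4.1 applies. It gives $W_k$ and $S'_k$, supported in $\operatorname{supp}\chi$, with
$$\bar\partial W_k+\sigma S'_k=R_k+\bar\partial P_k,\qquad \|W_k\|_s+\|S'_k\|_s\le C\,\|R_k+\bar\partial P_k\|_s .$$
Set
$$S_k=\frac{S'_k}{\varepsilon}-\frac{\bar\partial P_k}{w}.$$
Then (9) and (10) hold at order $k$, which completes the induction.

On $\operatorname{supp}(1-\chi)\cap\bigcup\overline{B_\alpha}$, the function $|w|$ is bounded below by a positive constant. Hence there is $M$, independent of $k$, with
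$$\|\bar\partial P_k\|_s+\|\bar\partial P_k/w\|_s\le M^k .$$
Therefore, with $C'$ independent of $k$,
$$x_k:=\|W_k\|_s+\|S_k\|_s\le C'\big(\|R_k\|_s+M^k\big). \tag{14}$$

### 5.4. Convergence

Put $x(t)=\sum_{k\ge1}x_kt^k$. By (9), (14) and submultiplicativity of the norm, there is $C''$ such that
$$x_k\le[t^k]\;C''\Big(t\,e^{x(t)}\big(1+x(t)\big)+\frac{Mt}{1-Mt}\Big)\qquad(k\ge1).$$
The right side is a polynomial in $x_1,\dots,x_{k-1}$ with nonnegative coefficients.

By the analytic implicit function theorem, the equation
$$y=C''\Big(t\,e^{y}(1+y)+\frac{Mt}{1-Mt}\Big)$$
has a convergent solution $y(t)=\sum_{k\geq1}y_kt^k$. Induction gives $x_k\le y_k$.

Hence $W$ and $S$ converge in $C^1$ on $\bigcup B_\alpha$ for small $|c|$, and they satisfy $\Delta=0$. By §5.1, $D$ is analytically flat. This contradiction proves Theorem A. ∎

## 6. Forms of square zero: proof of Theorem B

We now drop the standing assumptions on $D$ made in §2, and write $dd^c=\frac{i}{2\pi}\partial\bar\partial$.

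By the Hodge index theorem, the form $\int_X\alpha\wedge\beta\wedge\omega^{n-2}$ on $H^{1,1}(X,\mathbb R)$ has signature $(1,h^{1,1}-1)$. In particular, two orthogonal isotropic classes are proportional.

**Lemma 6.1.** *Let $\rho$ be a smooth closed real $(1,1)$-form with $\rho\wedge\rho=0$ and $\int_X\rho\wedge\omega^{n-1}\ge0$. Then its class contains a closed semipositive Lipschitz form $\rho'$ with $\rho'\wedge\rho'=0$.*

*Proof.* At each point, $\rho$ has at most one nonzero eigenvalue. Write $\rho=\rho_+-\rho_-$ for its positive and negative parts with respect to $\omega$. They are Lipschitz, and at each point one of them vanishes.

On the open set $\{\rho_+\ne0\}$ we have $\rho_+=\rho$, so $d\rho_+=0$ there. The derivatives of a Lipschitz function vanish almost everywhere on its zero set. Hence $d\rho_+=0$ as a current, and so $d\rho_-=0$.

The products $\rho_+^2$, $\rho_-^2$ and $\rho_+\wedge\rho_-$ all vanish, so $[\rho_+]$ and $[\rho_-]$ are proportional. If $\rho_+=0$, the integral condition forces $\rho=0$. Otherwise $[\rho]=\lambda[\rho_+]$ with $\lambda\ge0$, and we take $\rho'=\lambda\rho_+$. ∎

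*Proof of Theorem B.* The equivalence (1)⇔(2) follows from Theorem A.

**(2)⇒(3).** This is Brunella's construction [B]. A flat metric near $Y$ gives a function $\varphi=-\log|\sigma|^2$ that is pluriharmonic off $Y$. Take $t_0$ large. Choose a smooth convex nondecreasing function $g$ that is constant for $t\le t_0$ and equals $t$ for $t\gg t_0$.

Then $g(\varphi)$ extends by a constant to $X\setminus Y$ and defines a smooth metric on $\mathcal O(D)$. Its curvature is $g''(\varphi)\,d\varphi\wedge d^c\varphi$, which is semipositive and has square zero.

**(3)⇒(4).** A semipositive form $\rho$ with $\int_X\rho^2\wedge\omega^{n-2}=0$ has rank at most one everywhere.

**(4)⇒(2).** Take $\rho'\in c_1(D)$ as in Lemma 6.1. By the $\partial\bar\partial$-lemma and Schauder estimates, $\rho'$ is the curvature of a $C^2$ metric on $\mathcal O(D)$. Put $\varphi=-\log|\sigma|^2$, so that $dd^c\varphi=\rho'$ on $X\setminus Y$.

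The continuous form $\rho''=\rho'+dd^c\log(1+|\sigma|^2)$ is cohomologous to $\rho'$. With $g(t)=\log(1+e^t)$, it equals $g'(\varphi)\rho'+g''(\varphi)\,d\varphi\wedge d^c\varphi$ off $Y$. Hence
$$0=\int_X\rho'\wedge\rho''\wedge\omega^{n-2}=\int_{X\setminus Y}g''(\varphi)\,d\varphi\wedge d^c\varphi\wedge\rho'\wedge\omega^{n-2}.$$
The last integrand is nonnegative, so it vanishes. Thus $\rho'$ is a multiple of $d\varphi\wedge d^c\varphi$ wherever $d\varphi\ne0$. In particular, $d\varphi\wedge dd^c\varphi=0$.

Choose $h\in C_c^\infty(\mathbb R)$ with $h\ge0$ such that
$$T=h(\varphi)\,d\varphi\wedge d^c\varphi$$
is not identically zero. Then $T$ is a closed semipositive $C^1$ form on $X$ that vanishes near $Y$. It satisfies $T\wedge T=T\wedge\rho'=0$. By the Hodge index theorem, $[T]=\lambda c_1(D)$ with $\lambda>0$.

So $\mathcal O(D)$ has a metric with curvature $T/\lambda$. This metric is flat near $Y$, which proves (2). ∎

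## 7. Applications

### Proof of Corollary 1

Let $Y\subset X$ be a smooth curve of genus $g$ with $Y^2=0$. If $X$ is Kähler, Theorem A applies.

If $g\ne1$, then $K_X\cdot Y\ne0$ by adjunction, so $(K_X+mY)^2>0$ for a suitable integer $m$. A compact complex surface with a line bundle of positive square is projective [BHPV, Chapter IV], hence Kähler.

The only remaining case is an elliptic curve in a non-Kähler surface. It is covered by [CFSTZ, Theorem 1.6], which states that no elliptic curve in a compact complex surface is of class $(\gamma)$. ∎

### Proof of Corollary 2

Suppose $Y$ has finite type. By [U, Theorem 1], there is a strictly plurisubharmonic function on a punctured neighbourhood of $Y$ that tends to $+\infty$ at $Y$. Its maximum with a large constant extends to a plurisubharmonic exhaustion of $X\setminus Y$, strictly plurisubharmonic outside a compact set. By Grauert's theorem [G], such a surface is Stein exactly when it contains no compact curve.

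Suppose $Y$ has infinite type. By Corollary 1, it has a flat equation $u$. The maximum of $-\log|u|$ and a large constant gives a plurisubharmonic exhaustion.

For small $r>0$, the compact hypersurface $\{|u|=r\}$ is foliated by complex curves. A strictly plurisubharmonic function on $X\setminus Y$ would attain a maximum on this hypersurface. That is impossible along the leaf through the maximum point, so $X\setminus Y$ is not Stein. ∎

### Proof of Corollary 3

The holonomy group $G$ is finitely generated and abelian, and its multiplier homomorphism is injective. If some multiplier has modulus different from one, the Koenigs coordinate of that element linearizes its centralizer, and hence $G$. If $G$ is finite, averaging linearizes it.

In the remaining case, the multipliers define a non-torsion flat bundle $N$, with transition constants $t_{ij}$. For each $k$, truncating the formal linearization gives local first integrals $w_j$ that define $Y$ and satisfy
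$$w_i=t_{ij}w_j\big(1+O(w_j^k)\big).$$
So $Y$ is formally flat. Theorem A gives local equations $u_j$ with $u_i=t_{ij}u_j$.

The ratios $u_j/w_j$ define an element of $H^0(kY,\mathcal O)$, which is constant by Lemma 2.2. Hence, for any local holomorphic vector field $\xi$ tangent to the foliation, $\xi u_j$ vanishes to order at least $k$ along $Y$. Since $k$ is arbitrary, $\xi u_j=0$. The $u_j$ are therefore first integrals, and the holonomy is linear in these coordinates. ∎

### Proof of Theorem C

By Yau's theorem, every smooth real $(1,1)$-form in $2\pi c_1(X)$ is the Ricci form of a metric in any prescribed Kähler class. So we must decide when $c_1(X)$ contains a form of square zero. We use the Enriques–Kodaira classification [BHPV].

**Necessity.** If such a form exists, then $K_X^2=0$. By Lemma 6.1, one of $\pm c_1(K_X)$ contains a continuous semipositive form.

If $c_1(K_X)$ does, then $K_X$ has nonnegative degree on all curves. Together with $K_X^2=0$, this gives (a).

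Otherwise $K_X\cdot[\omega]<0$, so the Kodaira dimension is $-\infty$. Since $K_X^2=0$, the surface is either rational or a minimal ruled surface $\mathbb P(\mathcal E)$ over an elliptic curve.

If $X$ is rational, Riemann–Roch gives a divisor $D\in|-K_X|$. By Theorem B it is analytically flat, so (c) holds.

Let $X=\mathbb P(\mathcal E)$. If $\mathcal E$ were unstable, there would be a section $C$ with $-K_X\cdot C=C^2<0$, which is impossible. If $\mathcal E$ were semistable but not polystable, it would be a twist of the nonsplit extension of $\mathcal O$ by $\mathcal O$. Then $-K_X\sim2C$ for the distinguished section $C$. By [DPS, Example 1.7], the only closed positive current in $c_1(C)$ is the current of integration on $C$. This contradicts the existence of a continuous semipositive form in $c_1(X)$. Hence (b) holds.

**Sufficiency.** In case (a), a positive multiple of $K_X$ is the pullback of an ample bundle on a point or a curve. Pulling back a positive form gives a semipositive representative of $c_1(K_X)$ with square zero.

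In case (b), $\mathcal E$ is projectively unitary flat. Thus $X$ is a quotient of $\mathbb C\times\mathbb P^1$ by isometries of the product of the flat and round metrics. The quotient metric has $\mathrm{Ric}\ge0$ and $\det\mathrm{Ric}=0$.

In case (c), write $\mathcal O(D)|_D\cong N|_D$ with $N$ flat. Since $H^1(X,\mathcal O(-D))=H^1(X,K_X)=0$, the support of $D$ is connected. The surface contains a $(-1)$-curve, whose intersection number with $D$ is $1$, so the multiplicities of $D$ are coprime. Thus Lemma 2.2 applies. The dualizing sheaf of $D$ is trivial, so Serre duality gives
$$H^1(D,L)\cong H^0(D,L^{-1})^*=0\qquad\text{for every nontrivial flat }L. \tag{15}$$

Suppose $N$ is not torsion. The obstruction to extending a trivialization of $N(-D)$ from $kD$ to $(k+1)D$ lies in $H^1(D,N^{-k})$, which vanishes by (15). So $D$ is formally flat.

Suppose $N$ has finite order $m$. Then (15) and $H^1(X,\mathcal O)=0$ give $H^1(X,\mathcal O(jD))=0$ for $0\le j<m$. A nowhere zero section of $\mathcal O(mD)|_D$ therefore extends to $X$. So $\mathcal O(mD)$ is trivial near $Y$, and $D$ is analytically flat.

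In both cases, Theorem B gives a smooth semipositive form of square zero in $c_1(X)$. ∎
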